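# On the Computational Threshold for Multi-Spin Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider sampling and approximate counting for spin systems on graphs of maximum degree $\Delta$, with any number of spins, arbitrary fields and arbitrary positive pair interactions. A basic question is how strong the interactions may be before these tasks become intractable. The answer is known for the Ising model, but for general systems there has been a gap between algorithms and hardness. We close this gap, measuring strength by the Birkhoff coefficient $\tau$ of the interactions.

Our results come in two parts. First, if $(\Delta-1)\tau<1$, Glauber dynamics mixes in $O(n\log n)$ steps, and every fixed model has a deterministic approximation scheme. Second, at the critical point $(\Delta-1)\tau=1$, it mixes in $n^{3/2+1/(2\Delta-2)+o(1)}$ steps. This improves the bounds we know of even for the Ising model, where $\Omega(n^{3/2})$ steps can be necessary. Both mixing bounds are independent of the number of spins and of the fields. With known hardness results, it follows that if $\mathrm{NP}\ne\mathrm{RP}$, the class has a fully polynomial randomized approximation scheme exactly when $(\Delta-1)\tau\le1$.

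## 1 Introduction

Spin systems appear as Gibbs measures in physics, Markov random fields in statistics and weighted graph homomorphisms in combinatorics. In each setting one wants to draw samples and estimate the partition function. These tasks are easy for weak interactions and can be hard for strong ones. *Our goal is to find the exact boundary, and to decide what happens on it, without restricting the form of the interaction.*

For the Ising model the boundary is well understood. On graphs of maximum degree $\Delta$, efficient algorithms exist when the coupling $J$ satisfies $(\Delta-1)\tanh|J|<1$ (Mossel and Sly, 2013; Sinclair et al., 2014; Chen, Liu and Vigoda, 2021). The antiferromagnet is hard when $(\Delta-1)\tanh|J|>1$ (Sly and Sun, 2014; Galanis et al., 2016). More recently, polynomial mixing was proved in the case of equality (Bauerschmidt et al., 2024; Chen, Chen, Yin and Zhang, 2025; Prodromidis and Sly, 2024).

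Much less is known with three or more spins. For example, suppose that all edge weights lie in $[\beta,1]$. Dobrushin's condition covers $\beta>(\Delta-1)/(\Delta+1)$, while hardness is known for $\beta<(\Delta-2)/\Delta$. On cubic graphs this leaves the range from $1/3$ to $1/2$. We show that all of the remaining range is tractable, including its lower endpoint.

**Contributions.**

**(1) Algorithms below the threshold** (Sections 4 and 6.1). We bound the influences in an arbitrary system by the correlations of an Ising ferromagnet. This gives $O(n\log n)$ mixing and deterministic counting below the hardness threshold.

**(2) Mixing at the threshold** (Sections 5 and 6.2). Our main result is a bound of $n^{3/2+1/(2\Delta-2)+o(1)}$ on the critical mixing time. The exponent is at most $7/4$, and it tends to the lower bound $3/2$ as $\Delta$ grows. The earlier critical bounds that we know of concern two-spin systems and have exponents of at least $2$. Our proof pins random vertices and shows that this lowers the susceptibility at nearly the annealed rate, everywhere in the graph at once.

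**Related work.** Mixing under the condition of Dobrushin (1968) follows from path coupling (Bubley and Dyer, 1997). Deterministic counting for general weak interactions was obtained through correlation decay by Gamarnik and Katz (2012) and Lu and Yin (2013). Barvinok and Soberón (2017) and Patel and Regts (2017) obtained it through zero-freeness. Chen, Feng, Guo, Zhang and Zou (2025) reached the Dobrushin regime through coupling independence.

Our comparison lemma extends an inequality of Ding, Song and Sun (2023) for ferromagnetic Ising models. Our entropy argument uses entropic independence (Anari et al., 2022), localization (Chen and Eldan, 2022) and the shattering argument of Chen, Liu and Vigoda (2021). The idea of integrating a susceptibility bound along a localization comes from the critical Ising results cited above.

Section 2 fixes the setting and Section 3 describes the obstacles. Sections 4 and 5 develop the method, Section 6 states the results, and Section 7 lists what remains open. Proofs are in the appendix.

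## 2 Preliminaries

Let $G=(V,E)$ have $n\ge2$ vertices and maximum degree at most $\Delta\ge3$. Each edge $uv$ carries a positive $q\times q$ matrix $A_{uv}$, called its *interaction*. Each vertex $v$ carries a nonzero vector $b_v\in[0,\infty)^q$, called its *field*. The Gibbs distribution is
$$\mu(\sigma)=\frac1Z\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v)\prod_{v\in V}b_v(\sigma_v),$$
where $Z$ is the partition function. We restrict the spins at $v$ to the support of $b_v$.

**Strength of the interaction.** Let $J\ge0$ and $\tau=\tanh J$. The system belongs to the class $\mathcal S(\Delta,\tau)$ if
$$\frac{A_e(i,j)\,A_e(i',j')}{A_e(i,j')\,A_e(i',j)}\le e^{4J}\qquad\text{for all }e,i,i',j,j'. \tag{1}$$
Equivalently, each $A_e$ has Birkhoff contraction coefficient at most $\tau$. Ising couplings in $[-J,J]$ satisfy (1), and so do matrices with entries in $[e^{-2J},1]$. Changing fields and conditioning on spins both preserve (1).

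For $(\Delta-1)\tau\le1$ we write
$$\delta=1-(\Delta-1)\tau,\qquad \gamma=\frac{\Delta}{\Delta-1},\qquad D=\min\{\sqrt n,\,1/\delta\},$$
with $1/0=\infty$.

**Dynamics and entropy.** A step of Glauber dynamics picks a uniform vertex and resamples its spin given all the others. The mixing time $t_{\rm mix}(\xi)$ is the number of steps needed to come within total variation distance $\xi\in(0,1/2)$ of $\mu$ from the worst start.

For $f\ge0$, let $\operatorname{Ent}_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$. For $U\subseteq V$, let
$$e_f(U)=\mathbb E_{\sigma\sim\mu}\big[\operatorname{Ent}_{\mu(\cdot\mid\sigma_{V\setminus U})}f\big].$$
By the chain rule, $e_f$ is increasing in $U$, and $e_f(V)=\operatorname{Ent}_\mu f$. We write FPRAS and FPTAS for randomized and deterministic fully polynomial approximation schemes for $Z$.

**The reference ferromagnet.** For $U\subseteq V$, consider the Ising model on $G[U]$ with spins $s_v=\pm1$, coupling $J$ and no field. Define
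$$\Gamma^U_{vx}=\langle s_vs_x\rangle,\qquad R_v(U)=\sum_x\Gamma^U_{vx},\qquad \rho(U)=\lambda_{\max}(\Gamma^U).$$
Entries with an index outside $U$ are zero. Note that $\rho(U)\le\max_vR_v(U)$. We use two classical facts.

- *Griffiths' inequalities* (Griffiths, 1967; Kelly and Sherman, 1968). With nonnegative couplings and fields, magnetizations and two-point functions are nonnegative and are nondecreasing in every coupling and field.
- *Fisher's bound* (Fisher, 1967). $\Gamma^U_{vx}\le\sum_\omega\tau^{|\omega|}$, where the sum is over self-avoiding paths $\omega$ from $v$ to $x$ in $G[U]$.

There are at most $\gamma(\Delta-1)^\ell$ such paths of length $\ell\ge0$ starting at $v$. Hence
$$R_v(U)\le\gamma/\delta. \tag{2}$$

## 3 Obstacles to past approaches

**(a) Single-site contraction.** Under (1), a neighbor can change the conditional law of a spin by $\tau$ in total variation. Summing over neighbors gives the condition $\Delta\tau<1$. This count allows a disagreement to return along the edge by which it arrived, which is why it has $\Delta$ in place of $\Delta-1$.

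**(b) Reduction to trees.** With two spins, the self-avoiding walk tree of Weitz (2006) removes this loss. That reduction does not extend to general multi-spin systems. Indeed, uniqueness on the regular tree need not imply uniqueness on other graphs of the same degree (Sly, 2008).

**(c) Loss of slack.** The bound (2) is infinite at $\delta=0$. For the Ising model one can regain slack by Gaussian localization, which weakens the couplings. That operation uses the quadratic form of the Ising energy, which a general matrix $A_e$ does not have.

## 4 A framework for comparing spin systems

We first address (a) and (b). Write $\operatorname{osc}u=\max u-\min u$.

**Lemma 1.** *Let $\mu,\mu'$ be systems on the same graph, with the same interactions satisfying (1). Suppose that their fields have the same supports and that $\operatorname{osc}\log(b_v/b'_v)\le4g_v$ for every $v$. Then they have a coupling in which*
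$$\mathbb P(\sigma_x\ne\sigma'_x)\le m_x(g)\qquad\text{for all }x.$$
*Here $m_x(g)$ is the magnetization at $x$ of the Ising model on that graph with coupling $J$ and fields $g$.*

When both systems are Ising ferromagnets, the resulting bound on magnetizations is the inequality of Ding, Song and Sun (2023). Like their proof, ours reduces one field at a time to the cases $0$ and $\infty$. The coupling is a form of disagreement percolation (van den Berg and Maes, 1994).

Pinning a vertex $u$ to two different spins gives $g_y=J$ at its neighbors. Therefore, for any system on $G[U]$ satisfying (1), the two conditional laws have a coupling with
$$\mathbb P(\sigma_x\ne\sigma'_x)\le\langle s_x\mid s_u=1\rangle=\Gamma^U_{ux}\qquad\text{for all }x\in U. \tag{3}$$
Because (3) holds under all fields, it also controls entropy.

**Lemma 2.** *For every system in $\mathcal S(\Delta,\tau)$, every $f\ge0$ and every $U\subseteq V$,*
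$$\sum_{v\in U}\big(e_f(U)-e_f(U\setminus\{v\})\big)\le\rho(U)\,e_f(U).$$

The factor $\rho(U)$ depends on which vertices are pinned, but not on their values.

## 5 Proposed solution

To address (c), we leave the interactions unchanged and dilute the graph. Put $a=3^6$ and $T=\log(2e\Delta a^4)$. The following procedure is used only in the analysis.

> **Procedure 1: Random pinning**
>
> 1. Give each vertex an independent exponential clock of rate one.
> 2. When the clock of a vertex rings, reveal its spin.
> 3. Let $U_t$ be the set of vertices not yet revealed at time $t$. The *cost* is $\Lambda=\int_0^T\rho(U_t)\,dt$.

The cost bounds the loss of entropy. By time $T$, the unrevealed vertices typically form small components.

**Lemma 3.** *Let $(\Delta-1)\tau\le1$ and $K\ge0$. If $\mathbb P(\Lambda>K)\le e^{-K}/2$, then*
$$\operatorname{Ent}_\mu f\le2e^K\sum_{v}e_f(\{v\})\qquad\text{for all }f\ge0,$$
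*and $t_{\rm mix}(\xi)=O\big(e^Kn\log(n/\xi)\big)$, with an absolute implied constant.*

Fisher's bound gives $\mathbb ER_v(U_t)\le\gamma/t$, and we will show that $\rho(U)=O(D)$ for all $U$. Together these suggest a cost of $\gamma\log D$. However, $\rho(U_t)$ is determined by the region that happens to receive the fewest pins. Losing a factor $\log n$ at this point would give only a quasi-polynomial mixing bound. The next result shows that such regions contribute only a lower-order term.

**Proposition 1.** *For every $\Delta\ge3$ and $\varepsilon\in(0,1/4]$ there is $n_0$ such that, whenever $n\ge n_0$ and $(\Delta-1)\tau\le1$,*
$$\mathbb P\big(\Lambda>\gamma\log D+\varepsilon\log n\big)\le n^{-2}.$$

The reason is that a large susceptibility must be spread over many vertices, so that random pins are unlikely to miss it.

## 6 Analysis

### 6.1 Below the threshold

**Theorem 1.** *Let $\delta=1-(\Delta-1)\tau>0$.*

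*(a) Every system in $\mathcal S(\Delta,\tau)$ has $t_{\rm mix}(\xi)\le C(\Delta,\delta)\,n\log(n/\xi)$.*

*(b) Fix a positive symmetric matrix satisfying (1) and a positive field vector. The resulting model has an FPTAS on graphs of maximum degree $\Delta$.*

### 6.2 At the threshold

**Theorem 2.** *Let $(\Delta-1)\tau\le1$ and $\varepsilon>0$. Every system in $\mathcal S(\Delta,\tau)$ satisfies*
$$t_{\rm mix}(\xi)\le C(\Delta,\varepsilon)\,n^{1+\varepsilon}\,\min\{\sqrt n,1/\delta\}^{\Delta/(\Delta-1)}\log(n/\xi).$$
*In particular, $t_{\rm mix}(1/4)\le n^{3/2+1/(2\Delta-2)+o(1)}$ at the critical point.*

**Remark.** 1. The constants in Theorem 1(a) and Theorem 2 do not depend on $q$ or on the fields. No lower bound on marginal probabilities is needed.

2. Chen, Chen, Yin and Zhang (2025) show that the critical Ising model can require $\Omega(n^{3/2})$ steps. Our exponent exceeds theirs by $1/(2\Delta-2)$.

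### 6.3 Negative result

The following is due to Sly and Sun (2014) and Galanis et al. (2016). Let $\Delta\ge3$ and $0<\beta<(\Delta-2)/\Delta$. Unless $\mathrm{NP}=\mathrm{RP}$, the model with interaction $\left(\begin{smallmatrix}\beta&1\\1&\beta\end{smallmatrix}\right)$ and field $(1,1)$ has no FPRAS on graphs of maximum degree $\Delta$. This model has Birkhoff coefficient $(1-\beta)/(1+\beta)$, so their result meets Theorem 2 exactly.

**Corollary 1.** *Fix $\Delta\ge3$ and $\tau\in[0,1)$. Consider inputs from $\mathcal S(\Delta,\tau)$ with explicitly given rational matrices and fields. If $(\Delta-1)\tau\le1$, there is an FPRAS. If $(\Delta-1)\tau>1$, there is none unless $\mathrm{NP}=\mathrm{RP}$.*

## 7 Discussion

Extra spins, asymmetric interactions and arbitrary fields do not move the worst-case computational threshold. The threshold itself lies on the tractable side.

We leave two questions open. The first is whether the critical exponent is exactly $3/2$ for each fixed $\Delta$. Our argument treats a pinned vertex as deleted, and ignores any further damping caused by the field that it puts on its neighbors. The second is whether there is an FPTAS at the threshold, where we obtain only a randomized algorithm.

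# Appendix

## A Proofs of main results

### A.1 Proof of Theorem 1

By (2), $\Lambda\le\gamma T/\delta$ always. Lemma 3 then gives part (a).

For part (b), we use the main theorem of Chen, Feng, Guo, Zhang and Zou (2025). For a fixed positive symmetric interaction and a fixed positive field, it gives an FPTAS on bounded-degree graphs provided that the model is $C$-*coupling independent* for a constant $C$. This means that whenever two pinnings of a vertex set differ at one vertex, the conditional laws can be coupled with expected Hamming distance at most $C$. By (3) and (2), this holds with $C=\gamma/\delta$. ∎

### A.2 Proof of Theorem 2

We may assume $\varepsilon\le1/4$. Let $K=\gamma\log D+\varepsilon\log n$. Since $\gamma\le3/2$ and $D\le\sqrt n$, we have $K\le\log n$.

For $n\ge n_0$, Proposition 1 gives $\mathbb P(\Lambda>K)\le n^{-2}\le e^{-K}/2$, so Lemma 3 applies. For $n<n_0$, use $\rho(U)\le n$ and apply Lemma 3 with $K=n_0T$. ∎

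### A.3 Proof of Corollary 1

The class is closed under pinning, and Theorem 2 gives a polynomial-time approximate sampler for it. The reduction of Jerrum et al. (1986) therefore applies. At each vertex in turn, use samples to find a spin of conditional probability at least $1/(2q)$, estimate that probability, and pin the spin. The product of the estimates approximates $\mu(\sigma)$ for the final configuration $\sigma$, and this determines $Z$.

If $\tau>1/(\Delta-1)$, choose a rational $\beta$ with $1/(\Delta-1)<(1-\beta)/(1+\beta)\le\tau$. Then $\beta<(\Delta-2)/\Delta$, and the hardness result in Section 6.3 applies. ∎

### A.4 Proof of Proposition 1

We need three facts about the reference ferromagnet. They are proved in Appendix B.4.

**Lemma 4.** *Let $(\Delta-1)\tau\le1$ and $U\subseteq V$.*

*(a) For $u\in U$, we have $0\le R_v(U)-R_v(U\setminus\{u\})\le\Gamma^U_{vu}R_u(U)$.*

*(b) If $R\ge1$ and $R_v(U)\le R$, then $\sum_u(\Gamma^U_{vu})^2\le78R^{2/3}$.*

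*(c) $\rho(U)\le324\sqrt n$.*

**Step 1. Concentration.** Let $W\subseteq V$ satisfy $\max_uR_u(W)\le R$, where $R\ge1$. Delete each vertex of $W$ independently with probability $p=1-e^{-t}\le t$, and call the result $W_t$. A path of length $\ell$ survives with probability $e^{-t(\ell+1)}$. Fisher's bound gives
$$\mathbb ER_v(W_t)\le\gamma\sum_{\ell\ge0}e^{-t(\ell+1)}\le\gamma/t.$$

Expose the deletion indicators $I_u$ one at a time. By Lemma 4(a) and Griffiths' inequalities, deleting $u$ from any subset of $W$ lowers $R_v$ by an amount in $[0,c_u]$, where $c_u=\Gamma^W_{vu}R$. Hence the Doob martingale of $R_v(W_t)$ has increments $\alpha_u(p-I_u)$, with $\alpha_u\in[0,c_u]$ determined by the earlier indicators.

For $\lambda\ge0$, conditionally on those indicators,
$$\mathbb Ee^{\lambda\alpha_u(p-I_u)}\le\exp\big(p(\lambda\alpha_u+e^{-\lambda\alpha_u}-1)\big)\le\exp(t\lambda^2c_u^2/2).$$
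Lemma 4(b) gives $\sum_uc_u^2\le78R^{8/3}$. By Chernoff's bound, for $r>0$,
$$\mathbb P\big(R_v(W_t)>\gamma/t+r\big)\le\exp\Big(-\frac{r^2}{156\,t\,R^{8/3}}\Big).$$
Taking $t=j/R$ and $r=\eta R/j$ gives
$$\mathbb P\Big(R_v(W_{j/R})>\frac{(\gamma+\eta)R}{j}\Big)\le\exp\Big(-\frac{\eta^2R^{1/3}}{156\,j^3}\Big). \tag{4}$$

**Step 2. Stages.** Let $L=\log n$ and $\eta=\varepsilon/2$, so that $\gamma+\eta\le2$. Fix an integer $N\ge8$ large enough that, with $B=N/2$,
$$1+(\gamma+\eta)(1+\log N)\le(\gamma+\varepsilon)\log B. \tag{5}$$
Put $C_0=156N^3/\eta^2$ and $Q_k=n/B^k$. Implied constants below depend only on $\Delta$ and $\varepsilon$.

We divide time into consecutive stages of deterministic lengths, one for each $k\ge0$ with $Q_k\ge L^{3/4}$. The clocks may run past time $T$ for this purpose. If the earlier stages succeed, then stage $k$ starts with all $R_v\le Q_k$. This is trivially true for $k=0$. Each $R_v(U_t)$ is nonincreasing in $t$. Probabilities for a stage are conditional on the past and on the success of the earlier stages.

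**Step 3. Stages with $Q_k\ge L^4$.** Such a stage lasts for time $N/Q_k$. It succeeds if, for every $j=1,\dots,N$, all row sums are at most $(\gamma+\eta)Q_k/j$ once time $j/Q_k$ has elapsed. Taking $j=N$ shows that a successful stage ends with all $R_v\le Q_{k+1}$.

By (4), the failure probability is at most $nN\exp(-L^{4/3}/C_0)$. This is at most $n^{-4}$ for large $n$.

By (2) and Lemma 4(c), we always have $\rho\le324D$. The stages of this step with $Q_k>D$ last for total time at most $2N/D$, so they cost $O(1)$.

At most $1+\log D/\log B$ stages of this step have $Q_k\le D$. By (5), each successful one costs at most
$$1+(\gamma+\eta)\sum_{j=1}^{N-1}\frac1j\le(\gamma+\varepsilon)\log B.$$
Since $\log D\le L/2$, the total cost of this step is at most $\gamma\log D+\varepsilon L/2+O(1)$.

**Step 4. Stages with $L^{3/4}\le Q_k<L^4$.** Such a stage consists of $r_k=\lceil5C_0L/Q_k^{1/3}\rceil$ trials, each of length $N/Q_k$. It succeeds if it ends with all $R_v\le Q_{k+1}$.

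Every trial starts with all row sums at most $Q_k$. By (4) with $j=N$, a given $v$ has $R_v>Q_{k+1}$ after a trial with conditional probability at most $\exp(-Q_k^{1/3}/C_0)$. The probability that this happens in all $r_k$ trials is at most $n^{-5}$. So the stage fails with probability at most $n^{-4}$.

The stage costs at most $Nr_k$. There are $O(\log L)$ such stages, and the $Q_k$ form a geometric sequence bounded below by $L^{3/4}$. Their total cost is therefore $O(L^{3/4})$.

**Step 5. Total cost.** If all stages succeed, then $\rho\le L^{3/4}$ afterwards. Any time remaining before $T$ costs at most $TL^{3/4}$. There are $O(L)$ stages. Hence, with probability at least $1-O(Ln^{-4})$,
$$\Lambda\le\gamma\log D+\varepsilon L/2+O(L^{3/4}).$$
The proposition follows for large $n$. ∎

## B Proofs of auxiliary results

### B.1 Proof of Lemma 1

We use induction on the number of vertices and, for a fixed graph, on the number of positive entries of $g$. If $g=0$, then $\mu=\mu'$ and there is nothing to prove.

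Otherwise choose $v$ with $g_v>0$. Let $g^0$ be $g$ with that entry set to zero, and let $\theta=m_v(g^0)$.

**Step 1. Splitting the ferromagnet.** We have
$$e^{g_vs_v}=e^{-g_v}\big(1+(e^{2g_v}-1)\mathbf 1[s_v=1]\big).$$
Therefore
$$m_x(g)=(1-\pi)\,m_x(g^0)+\pi\,m_x^+,\qquad\text{where }\ \frac{\pi}{1-\pi}=(e^{2g_v}-1)\frac{1+\theta}{2}. \tag{6}$$
Here $m_v^+=1$. For $x\ne v$, $m_x^+$ is the magnetization on the graph without $v$, with fields $g_y+J\mathbf 1[y\sim v]$.

**Step 2. Equalizing the fields at $v$.** Let $u=\log(b_v/b'_v)$. For $\ell\in[\min u,\max u]$, define two functions of $\sigma_v$:
$$w=\min\{1,e^{\ell-u}\},\qquad w'=\min\{1,e^{u-\ell}\}.$$
At $\ell=\min u$ we have $w'\equiv1$, and at $\ell=\max u$ we have $w\equiv1$. By continuity, we can choose $\ell$ so that $\mu(w)=\mu'(w')$. Call this common value $1-p$, and set
$$\nu=\frac{w\mu}{1-p},\qquad \nu'=\frac{w'\mu'}{1-p}.$$
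Since $b_vw=e^\ell b'_vw'$, the pair $\nu,\nu'$ satisfies the hypothesis with $g^0$. By induction, it has a coupling with disagreement probabilities at most $m_x(g^0)$.

**Step 3. Showing that $p\le\pi$.** Assume $p>0$. Let $\alpha=\max u-\ell$ and $\alpha'=\ell-\min u$, and let $Y$ be the event $u(\sigma_v)>\ell$. Then
$$\frac p{1-p}=\nu(1/w-1)\le(e^{\alpha}-1)\,\nu(Y),$$
$$\frac p{1-p}=\nu'(1/w'-1)\le(e^{\alpha'}-1)\,\nu'(Y^c).$$
In particular $\alpha,\alpha'>0$. The coupling of Step 2 gives $\nu(Y)+\nu'(Y^c)\le1+\theta$.

The function $t\mapsto1/(e^t-1)$ is convex and decreasing on $(0,\infty)$, and $\alpha+\alpha'\le4g_v$. Hence
$$1+\theta\ge\frac p{1-p}\Big(\frac1{e^{\alpha}-1}+\frac1{e^{\alpha'}-1}\Big)\ge\frac p{1-p}\cdot\frac2{e^{2g_v}-1}.$$
Comparing with (6) gives $p\le\pi$.

**Step 4. The coupling.** Since $(1-\pi)\nu\le w\mu\le\mu$, and likewise for $\mu'$, there are probability measures $\psi,\psi'$ with
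$$\mu=(1-\pi)\nu+\pi\psi,\qquad\mu'=(1-\pi)\nu'+\pi\psi'.$$
The densities $\psi/\mu$ and $\psi'/\mu'$ depend only on the spin at $v$.

With probability $1-\pi$, use the coupling of Step 2. With probability $\pi$, draw the spins $i,i'$ at $v$ from the marginals of $\psi,\psi'$. The remaining spins must then have laws $\mu(\cdot\mid\sigma_v=i)$ and $\mu'(\cdot\mid\sigma'_v=i')$.

These are systems on the graph without $v$. By (1), the logarithm of the ratio of their fields at $y$ has oscillation at most $4g_y+4J\mathbf 1[y\sim v]$. By induction, they have a coupling with disagreement probabilities at most $m^+_x$. Equation (6) completes the proof. ∎

### B.2 Proof of Lemma 2

Assume that $U$ is nonempty, and write $\rho=\rho(U)$.

**Step 1. Variance.** Let $\tilde\mu$ be any system on $G[U]$ satisfying (1). On tuples $h=(h_v)_{v\in U}$ of mean-zero single-site functions, define
$$(\Psi h)_u=\sum_x\mathbb E_{\tilde\mu}[h_x(\sigma_x)\mid\sigma_u].$$
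This operator is self-adjoint for the inner product $\sum_v\mathbb E_{\tilde\mu}[h_vh'_v]$. Its quadratic form is $\operatorname{Var}_{\tilde\mu}(\sum_vh_v)$.

Suppose that $\Psi h=\lambda h$ with $h\ne0$, and put $o_v=\operatorname{osc}h_v$. Then $o\neq0$, and (3) gives $\lambda o\le\Gamma^Uo$ entrywise. Taking the inner product with $o$ gives $\lambda\le\rho$. Thus
$$\operatorname{Var}_{\tilde\mu}\Big(\sum_vh_v\Big)\le\rho\sum_v\operatorname{Var}_{\tilde\mu}h_v. \tag{7}$$

**Step 2. Entropy.** This step follows Anari et al. (2022). Let $\hat\mu$ be $\mu$ conditioned on the spins outside $U$. For positive single-site functions $w_v$, let
$$F(w)=\log\mathbb E_{\hat\mu}\prod_{v\in U}w_v(\sigma_v)^{1/\rho}.$$
Given a direction $\dot w$, put $h_v=\dot w_v/w_v$. The second derivative of $F$ in that direction is
$$\rho^{-2}\operatorname{Var}_{\tilde\mu}\Big(\sum_vh_v\Big)-\rho^{-1}\sum_v\mathbb E_{\tilde\mu}h_v^2,$$
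where $\tilde\mu$ is $\hat\mu$ with its fields multiplied by $w_v^{1/\rho}$. By (7), $F$ is concave.

Let $\nu$ have positive density with respect to $\hat\mu$, and take $w_v=\nu_v/\hat\mu_v$, the ratio of the marginals. The tangent plane at $w\equiv1$ gives
$$F(w)\le\rho^{-1}\sum_v\big(\hat\mu_v(w_v)-1\big)=0.$$
The Gibbs variational inequality then gives
$$\rho^{-1}\sum_v\mathrm{KL}(\nu_v\|\hat\mu_v)\le\mathrm{KL}(\nu\|\hat\mu)+F(w)\le\mathrm{KL}(\nu\|\hat\mu).$$

For $f>0$ and $\nu\propto f\hat\mu$, this says that
$$\sum_{v\in U}\operatorname{Ent}_{\hat\mu}\big(\mathbb E_{\hat\mu}[f\mid\sigma_v]\big)\le\rho\operatorname{Ent}_{\hat\mu}f.$$
Average over the spins outside $U$. By the chain rule, the term for $v$ becomes $e_f(U)-e_f(U\setminus\{v\})$. The case $f\ge0$ follows by continuity. ∎

### B.3 Proof of Lemma 3

Replace $A_e(i,j)$ by $A_e(i,j)A_e(1,1)/\big(A_e(i,1)A_e(1,j)\big)$. Absorb the removed factors into the fields, and normalize each $b_v$ to a probability vector. This leaves $\mu$ unchanged and puts all interaction entries in $[e^{-4J},e^{4J}]$.

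Since $(\Delta-1)\tau\le1$, we have $e^{4J\Delta}\le(\Delta/(\Delta-2))^{2\Delta}\le a$. At most $\Delta|S|$ edges meet a set $S$. Therefore
$$a^{-2|S|}\le\frac{\mu(\sigma_S\mid\sigma_{V\setminus S})}{\prod_{v\in S}b_v(\sigma_v)}\le a^{2|S|}. \tag{8}$$

**Step 1. Conservation of entropy.** Let $\Lambda_t=\int_0^t\rho(U_r)\,dr$. Each vertex of $U_t$ is removed at rate one. By Lemma 2, $e^{\Lambda_t}e_f(U_t)$ is a submartingale.

Stop it at $\zeta=\min\{T,\inf\{t:\Lambda_t>K\}\}$. Then $\Lambda_\zeta\le K$, and $\zeta<T$ implies $\Lambda>K$. Hence
$$e_f(V)\le e^K\,\mathbb Ee_f(U_T)+e^K\,\mathbb P(\Lambda>K)\,e_f(V).$$
By hypothesis, the last term is at most $e_f(V)/2$. So $e_f(V)\le2e^K\,\mathbb Ee_f(U_T)$.

**Step 2. Small components.** Given the spins outside $U_T$, the components of $G[U_T]$ are independent. Entropy tensorizes for product measures, so $e_f(U_T)\le\sum_Se_f(S)$, where $S$ runs over these components.

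We bound $e_f(S)$ by the perturbation argument of Holley and Stroock (1987). The entropy of $f$ is the infimum, over constants $c>0$, of the expectation of $f\log(f/c)-f+c$, which is nonnegative. The average conditional entropy at $v$ is the same infimum over functions $c$ that do not depend on $\sigma_v$.

By (8), each of these quantities changes by a factor of at most $a^{2|S|}$ when the conditional law on $S$ is replaced by the product of the $b_v$. Tensorization for that product measure gives
$$e_f(S)\le a^{4|S|}\sum_{v\in S}e_f(\{v\}).$$

At most $(e\Delta)^k$ connected sets of size $k$ contain a given vertex (Borgs et al., 2013). Each lies in $U_T$ with probability $e^{-Tk}$. By the choice of $T$,
$$\mathbb Ee_f(U_T)\le\sum_ve_f(\{v\})\sum_{k\ge1}(e\Delta a^4e^{-T})^k=\sum_ve_f(\{v\}).$$
Together with Step 1, this proves the entropy inequality.

**Step 3. Mixing.** One step of the dynamics maps a density $f$ to $n^{-1}\sum_v\mathbb E_\mu[f\mid\sigma_{V\setminus\{v\}}]$. By convexity and the chain rule, the new density has entropy at most
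$$\operatorname{Ent}_\mu f-\frac1n\sum_ve_f(\{v\})\le\Big(1-\frac{e^{-K}}{2n}\Big)\operatorname{Ent}_\mu f.$$

After $\lceil n\log(2n/\xi)\rceil$ steps, every vertex has been chosen except with probability at most $\xi/2$. Condition on a sequence of choices that covers $V$. Apply (8) to the last update of each vertex. This shows that the law of the chain is at most $a^{2n}\prod_vb_v$, which is at most $a^{4n}\mu$.

Its relative entropy with respect to $\mu$ is therefore at most $4n\log a$. By the contraction above and Pinsker's inequality, a further $O(e^Kn\log(n/\xi))$ steps bring it within $\xi/2$ of $\mu$. ∎

### B.4 Proof of Lemma 4

Steps 1 and 2 give short proofs of standard Ising estimates. Susceptibility bounds of order $\sqrt n$ also appear in the work on critical Ising mixing cited in Section 1.

Applying (3) to the Ising model on $G[U]$ with coupling $J$ and arbitrary real fields gives
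$$\operatorname{Cov}(s_v,s_x)=2\,\mathbb P(s_v=1)\,\mathbb P(s_v=-1)\big(\mathbb E[s_x\mid s_v=1]-\mathbb E[s_x\mid s_v=-1]\big)\le\Gamma^U_{vx}. \tag{9}$$

**Step 1. Deleting a vertex.** By spin-flip symmetry, conditioning on $s_u=1$ does not change $\langle s_vs_x\rangle$. Under this conditioning, $s_v$ has mean $\Gamma^U_{vu}$. Applying (9) on $U\setminus\{u\}$ gives
$$\Gamma^U_{vx}\le\Gamma^{U\setminus\{u\}}_{vx}+\Gamma^U_{vu}\Gamma^U_{ux}.$$
This also holds if $v=u$ or $x=u$. Summing over $x$ gives the upper bound in (a). The lower bound follows from Griffiths' inequalities.

**Step 2. Magnetization.** Let $m_v(H)$ be the magnetization in an induced subgraph $H$ under a uniform field $h>0$. We show that
$$m_v(H)\le5h^{1/3}. \tag{10}$$

List the neighbors of $v$ in $H$ as $y_1,y_2,\dots$, and put $m_i=m_{y_i}(H-v)$. Let $m_i^\pm$ be the same magnetization after adding the field $\pm J$ at $y_1,\dots,y_{i-1}$. Adding these fields one at a time gives
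$$\frac{1+m_v(H)}{1-m_v(H)}=e^{2h}\prod_i\frac{1+\tau m_i^+}{1-\tau m_i^-}.$$

Apply Lemma 1 on $H-v$ to the uniform fields $h$ and $-h$, each with $J$ added at $y_1,\dots,y_{i-1}$. The two magnetizations at $y_i$ are $m_i^+$ and $-m_i^-$. Hence $m_i^++m_i^-\le2m_i$. Also $t_i=m_i^+-m_i\ge0$ by Griffiths' inequalities. Therefore
$$\frac{1+\tau m_i^+}{1-\tau m_i^-}\le\frac{1+\tau m_i+\tau t_i}{1-\tau m_i+\tau t_i}\le\frac{1+\tau m_i}{1-\tau m_i}.$$
Taking logarithms gives
$$\operatorname{artanh}m_v(H)\le h+\sum_i\operatorname{artanh}(\tau m_i). \tag{11}$$

Let $d=\Delta-1\ge2$. Let $z$ be the largest value of $m_y(H)$ over induced subgraphs $H$ and vertices $y$ of degree at most $d$ in $H$. Every $m_i$ in (11) is at most $z$, and $\tau\le1/d$. Applying (11) to a maximizer and expanding in power series gives
$$h\ge\operatorname{artanh}z-d\operatorname{artanh}(z/d)\ge\frac{z^3}{3}\Big(1-\frac1{d^2}\Big)\ge\frac{z^3}4.$$

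Now use $\operatorname{artanh}y\le4y/3$ for $0\le y\le1/2$. For any vertex, (11) gives
$$m_v(H)\le h+2z\le h+2(4h)^{1/3}.$$
This proves (10) for $h\le1$. For $h>1$ it is trivial.

**Step 3. Fluctuations on a set.** For nonempty $S\subseteq U$, let $M_S=\sum_{x\in S}s_x$. Let $\phi^2=\langle M_S^2\rangle$ in the zero-field model on $G[U]$.

By (9), the second derivative of $h\mapsto\log\langle e^{hM_S}\rangle$ is at most $\phi^2$. So $\langle e^{hM_S}\rangle\le e^{h^2\phi^2/2}$. By symmetry,
$$\langle M_Se^{hM_S}\rangle=\langle M_S\sinh(hM_S)\rangle\ge h\phi^2.$$
With the field $h=1/\phi$ on $S$, the mean of $M_S$ is therefore at least $e^{-1/2}\phi$.

By Griffiths' inequalities and (10), the same mean is at most $5|S|\phi^{-1/3}$. Hence $\phi^{4/3}\le9|S|$, and
$$\langle M_S^2\rangle^{1/2}\le6|S|^{3/4}. \tag{12}$$

**Step 4. Proof of (b).** Let $S$ index the $k$ largest entries in row $v$ of $\Gamma^U$. Their sum is $\langle s_vM_S\rangle$, which is at most $6k^{3/4}$ by (12). So the $k$th largest entry is at most $6k^{-1/4}$. Splitting the row at $k=R^{4/3}$ gives
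$$\sum_u(\Gamma^U_{vu})^2\le\sum_{k\le R^{4/3}}36k^{-1/2}+6R^{-1/3}\cdot R\le78R^{2/3}.$$

**Step 5. Proof of (c).** Let $\varphi\ge0$ be a unit eigenvector of $\Gamma^U$ for the eigenvalue $\rho(U)$. The set $S_t=\{x:\varphi_x>t\}$ has at most $\min\{n,t^{-2}\}$ elements, and $\sum_x\varphi_xs_x=\int_0^\infty M_{S_t}\,dt$. By Minkowski's inequality and (12),
$$\rho(U)^{1/2}\le6\int_0^\infty\min\{n,t^{-2}\}^{3/4}\,dt=18\,n^{1/4}.$$
Squaring gives (c). ∎
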